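\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,tikz-cd}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{defn}[thm]{Definition}

\newcommand{\cG}{\mathcal{G}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\rmH}{{\rm H}}
\newcommand{\pt}{{\rm pt}}
\newcommand{\sq}{/\!\!/}
\newcommand{\Vect}{{\sf Vec}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cl}{cl}

\begin{document}

\title[Locally split 2-groups]{Locally split 2-groups, link invariants, and the Weisfeiler--Leman dimension of finite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

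\begin{abstract}
For every $r$, we construct a nonsplit 2-group extension of a finite group that splits, in a compatible way, over all subgroups with $r$ generators. We deduce that modular categories are not determined by the invariants of any finite collection of links and 3-manifolds. The same mechanism applied to gerbes shows that the Weisfeiler--Leman dimension of finite groups is unbounded. In fact, its maximum over groups of order at most $N$ is $\Theta(\log N)$.
\end{abstract}

\maketitle

\section{Introduction}

A finite group $G$ and a 3-cocycle $\omega\in Z^3(G;U(1))$ determine a 2-group
\begin{equation}\label{eq:ext}
1\to \pt\sq U(1)\to \cG\to G\to 1.
\end{equation}
They also determine a unitary modular category $\cZ(G,\omega)$, the \emph{twisted double} of $G$. Any modular category assigns a number to each framed oriented link whose components are colored by simple objects. Framed unknots and the Hopf link give the \emph{modular data} $(S,T)$. Mignard and Schauenburg found that these do not determine the category~\cite{MS}. This left the problem of whether some longer finite list of links does. We show that no such list exists.

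\begin{defn}\label{defn:agree}
Two modular categories \emph{agree up to rank $r$} if there is a bijection between their isomorphism classes of simple objects with the following property. For every framed oriented link $L\subset S^3$ such that $\pi_1(S^3\setminus L)$ is generated by $r$ elements, corresponding colorings of $L$ have equal invariants.
\end{defn}

\begin{thm}[Theorem~\ref{thm:links}]\label{thmA}
For every $r$ and every odd prime $p$, there are a finite $p$-group $G$ and a cocycle $\omega$ such that $\cZ(G,\omega)$ and $\cZ(G,1)$ agree up to rank $r$ but are inequivalent as braided fusion categories.
\end{thm}

Theorem~\ref{thmA} comes from a statement about the extension~\eqref{eq:ext}. For a subgroup $K\le G$, consider the lifting problem
\begin{equation}\label{eq:lift}
\begin{tikzcd}[column sep=huge]
 & \pt\sq\cG\arrow[d]\\
\pt\sq K\arrow[ur,dashed]\arrow[r] & \pt\sq G.
\end{tikzcd}
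\end{equation}
Berwick-Evans, Cliff, Murray, Nakade and Phillips identify such lifts with trivializations of a 2-gerbe, and show that any two lifts differ by a gerbe~\cite{BCMNP}. So a lift is a piece of data, and one can ask that lifts over different subgroups match. We call $\cG$ \emph{$r$-locally split} if isomorphism classes of lifts can be chosen for all subgroups $K$ with $r$ generators, compatibly with restriction.

\begin{thm}[Theorem~\ref{thm:local}]\label{thmB}
For every $r$ and every odd prime $p$, some finite $p$-group has an extension~\eqref{eq:ext} that is $r$-locally split but not split.
\end{thm}

The 2-gerbes in Theorem~\ref{thmB} are built from gerbes with twisted coefficients, that is, from ordinary group extensions. Compatible local trivializations make a nonsplit extension hard to tell apart from the split one. This settles a second problem: whether the Weisfeiler--Leman algorithm of some fixed dimension decides isomorphism of finite groups. The gerbes behind Theorem~\ref{thmB} already show that it does not, and a more economical choice of gerbe gives the optimal order of growth.

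\begin{thm}[Theorem~\ref{thm:WL}]\label{thmC}
For every prime $p$ and every $k\ge2$, there are two nonisomorphic groups of order $p^{O(k)}$ that the $k$-dimensional Weisfeiler--Leman algorithm does not distinguish. They have nilpotency class $2$, and exponent $p$ when $p$ is odd. The largest Weisfeiler--Leman dimension of a group of order at most $N$ is $\Theta(\log N)$.
\end{thm}

\subsection{Modular categories and their link invariants}
The examples of~\cite{MS} are Galois conjugate twisted doubles of nonabelian groups of order $pq$. The smallest ones were soon told apart by adding the Whitehead link to the modular data~\cite{BDGRTW}, by adding the Borromean rings~\cite{KMS}, and by using other small knots and links~\cite{DT}. They are also separated by mapping class group representations of surfaces other than the closed torus~\cite{WW}. Delaney, Kim and Plavnik explained the behavior of their link invariants through zesting~\cite{DKP}. These papers pursue a small complete set of topological invariants for modular categories. To our knowledge, it has remained open whether a finite complete set exists.

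Theorem~\ref{thmA} excludes every finite set. It also excludes some infinite ones, such as all links of bounded bridge number or bounded braid index. The same examples show that the mapping class group representations of closed surfaces of bounded genus do not suffice either; see Corollary~\ref{cor:finite}.

\subsection{The Weisfeiler--Leman dimension of groups}
The $k$-dimensional Weisfeiler--Leman algorithm is an isomorphism test that repeatedly refines a coloring of $k$-tuples. It runs in polynomial time for fixed $k$. Cai, F\"urer and Immerman showed that no fixed $k$ works for all graphs~\cite{CFI}. Brachter and Schweitzer began the study of the algorithm for finite groups, and left open whether a fixed $k$ works there~\cite{BS1}. A positive answer would have put group isomorphism in polynomial time.

The evidence was mixed. The groups built in~\cite{BS1} from the graphs of~\cite{CFI} are distinguished in bounded dimension. Bounded dimension also detects many structural invariants~\cite{BS2} and identifies several large classes of groups~\cite{GL}. On the other hand, logarithmic lower bounds are known for weaker tests: for subgroup profiles by Wilson~\cite{Wilson}, and for the count-free algorithm by Grochow and Levet~\cite{GL}. We know of no earlier unbounded lower bound for the full algorithm. Theorem~\ref{thmC} says that in the worst case it needs, up to a constant factor, as many dimensions as the trivial bound coming from a generating set.

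\subsection{Local trivializations}
The point of view we take from~\cite{BCMNP} is to work with trivializations themselves, at the level of cochains. Vanishing of $[\omega|_K]$ for small $K$ controls closed 3-manifolds with small fundamental group. Links require more, because one bijection of colors must serve for all subgroups at once. Compatibility of the lifts is what provides this bijection.

Several other ingredients are borrowed. Passing from a group extension to a 3-cocycle is the usual Morita duality for pointed fusion categories~\cite{Naidu}. The relation between twisted doubles and transgression is explained in~\cite{Willerton}. Taking a cup product of two locally trivial classes is the mechanism of Quillen's nilpotence argument~\cite{Quillen}. Turning local solutions of a linear system into a strategy for a pebble game goes back to~\cite{CFI,ABD}. In \S\ref{sec:expander} we use dimension expanders~\cite{LZ}, viewed as quiver representations as in~\cite{Reineke}, together with a closure operation modeled on Hrushovski's~\cite{Hrushovski}.

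\subsection{Outline and conventions}
Section~\ref{sec:review} collects the facts we need about lifts and twisted doubles. Theorem~\ref{thmB} is proved in \S\ref{sec:local}, Theorem~\ref{thmA} in \S\ref{sec:links}, and Theorem~\ref{thmC} in \S\ref{sec:WL}. Two standard lemmas on quiver representations are proved in the appendices.

A group is \emph{$r$-generated} if it has a generating set with at most $r$ elements. Cochains valued in $U(1)$ are written multiplicatively, and cochains valued in modules additively. Fusion categories are over $\mathbb C$, and all vector spaces are finite-dimensional.

\section{Review of 2-groups and twisted doubles}\label{sec:review}

Everything in this section is known. Fix a finite group $G$ and a normalized cocycle $\omega\in Z^3(G;U(1))$, with associated 2-group $\cG$.

\subsection{Lifts and trivializations}
We use the following case of \cite[Theorem~1.4 and \S4.3]{BCMNP}.

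\begin{prop}\label{prop:source}
Isomorphism classes of lifts~\eqref{eq:lift} correspond to 2-cochains $t\colon K\times K\to U(1)$ satisfying
\[
\omega(g,h,k)=dt(g,h,k)=\frac{t(h,k)\,t(g,hk)}{t(gh,k)\,t(g,h)}\qquad(g,h,k\in K),
\]
taken modulo coboundaries. If lifts exist, their classes form a torsor over $\rmH^2(K;U(1))$.
\end{prop}

We call such a cochain $t$ a \emph{trivialization} of $\omega$ over $K$. The extension is \emph{split} if there is a trivialization over $G$, that is, if $[\omega]=0$.

\subsection{Twisted doubles}\label{sec:doubles}
Let $\Vect_G^\omega$ be the category of $G$-graded vector spaces, where the associator multiplies by $\omega(g,h,k)$ in degrees $(g,h,k)$. The twisted double $\cZ(G,\omega)$ is its Drinfeld center~\cite{DPR,EGNO}. An object is a graded vector space $X=\bigoplus_g X_g$ with isomorphisms $x\triangleright\colon X_g\to X_{xgx^{-1}}$ for $x\in G$, such that
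\begin{equation}\label{eq:twisted}
(xy)\triangleright v=\frac{\omega(x,y,g)\,\omega(xyg(xy)^{-1},x,y)}{\omega(x,ygy^{-1},y)}\;x\triangleright(y\triangleright v),\qquad v\in X_g.
\end{equation}
The braiding sends $u\otimes v\in X_g\otimes Y_h$ to $(g\triangleright v)\otimes u$. A simple object is supported on the conjugacy class of some $g$. It corresponds to an irreducible projective representation $X_g$ of the centralizer $C(g)$, with multiplier given by~\eqref{eq:twisted}. For $K\le G$, the subspace $X|_K=\bigoplus_{g\in K}X_g$ is an object of $\cZ(K,\omega|_K)$.

\begin{ex}\label{ex:untwisted}
When $\omega=1$, an object is an equivariant vector bundle for the conjugation action of $G$ on itself. It is determined up to isomorphism by its \emph{character}, the function $(g,x)\mapsto\tr(x\mid X_g)$ on commuting pairs.
\end{ex}

\begin{ex}\label{ex:Ft}
A trivialization $t$ over $K$ makes the identity functor into a monoidal equivalence $\Vect_K^\omega\to\Vect_K$, whose tensor structure is the scalar $t(g,h)$ in degrees $(g,h)$. It induces a braided equivalence
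\[
F_t\colon\cZ(K,\omega|_K)\to\cZ(K,1).
\]
The object $F_t(X)$ has the same graded vector space as $X$, with the linear action
\begin{equation}\label{eq:untwist}
x\cdot v=\frac{t(x,g)}{t(xgx^{-1},x)}\;x\triangleright v,\qquad v\in X_g.
\end{equation}
\end{ex}

\subsection{Invariants of links and 3-manifolds}\label{sec:invariants}
The category $\cZ(G,\omega)$ has a unique spherical structure with positive dimensions \cite[Proposition~8.23]{ENO}, and we always use this one. Every braided equivalence between twisted doubles preserves it. Its categorical trace is the ordinary trace on underlying vector spaces.

Every framed oriented link is the closure of a braid with the blackboard framing. If a coloring of the link gives the strands the colors $X^1,\dots,X^m$, then the invariant of the colored link is the trace of the braid acting on $X^1\otimes\dots\otimes X^m$.

The Reshetikhin--Turaev theory of $\cZ(G,\omega)$ is the Turaev--Viro theory of $\Vect_G^\omega$ \cite[Chapter~17]{TV}, which is Dijkgraaf--Witten theory~\cite{DW}. Its value on a closed connected oriented 3-manifold $Y$ is
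\begin{equation}\label{eq:DW}
Z_\omega(Y)=\frac1{|G|}\sum_{\rho\colon\pi_1(Y)\to G}\langle\rho^*\omega,[Y]\rangle .
\end{equation}
The theory gives unitary representations of mapping class groups of closed surfaces. The trace of a mapping class is the value of $Z_\omega$ on its mapping torus.

\section{Locally split 2-groups}\label{sec:local}

In this section we prove Theorem~\ref{thmB}. We first reduce it to the analogous statement for gerbes, and then construct the gerbe as a cup product.

\subsection{Defining local splittings}

\begin{defn}\label{defn:local}
An \emph{$r$-local splitting} of $\omega\in Z^3(G;U(1))$ consists of a trivialization $t_K$ over each $r$-generated subgroup $K\le G$. We require that $t_K|_{K'}$ and $t_{K'}$ differ by a coboundary whenever $K'\le K$ are both $r$-generated.
\end{defn}

By Proposition~\ref{prop:source}, $\omega$ has an $r$-local splitting exactly when $\cG$ is $r$-locally split. There is a parallel notion one degree lower. Let $H$ be a finite group, $B$ an $\F_pH$-module, and $e\in Z^2(H;B)$ a normalized cocycle, which we regard as a gerbe on $\pt\sq H$.

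\begin{defn}\label{defn:localgerbe}
An \emph{$r$-local splitting} of $e$ consists of a 1-cochain $f_K\colon K\to B$ with $df_K=e|_K$ for each $r$-generated subgroup $K\le H$. We require that $f_K|_{K'}-f_{K'}$ be a coboundary whenever $K'\le K$ are both $r$-generated.
\end{defn}

\subsection{From gerbes to 2-gerbes}
Given $(H,B,e)$, put $G=B^*\rtimes H$. The projection $\xi\colon G\to B^*$ is a 1-cocycle. Let $\psi\colon\F_p\to U(1)$ be a nontrivial character. Pull $e$ back to $G$, and use the evaluation pairing $B^*\otimes B\to\F_p$ to define
\[
\omega_e=\psi(\xi\cup e)\in Z^3(G;U(1)).
\]

\begin{lem}\label{lem:transfer}
If $e$ has an $r$-local splitting, then so does $\omega_e$.
\end{lem}

\begin{proof}
An $r$-generated subgroup $K\le G$ has $r$-generated image $\bar K\le H$. Set $t_K=\psi(-\xi\cup f_{\bar K})$. Since $d(\xi\cup f_{\bar K})=-\xi\cup e$, this trivializes $\omega_e$ over $K$. Adding a coboundary $db$ to $f_{\bar K}$ changes $-\xi\cup f_{\bar K}$ by $d(\xi\cup b)$. So the compatibility of the $f_{\bar K}$ implies that of the $t_K$.
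\end{proof}

\begin{lem}\label{lem:nonzero}
If $p$ is odd and $[e]\ne0$, then $[\omega_e]\neq0$ in $\rmH^3(G;U(1))$.
\end{lem}

\begin{proof}
Consider the Lyndon--Hochschild--Serre spectral sequence of $B^*\to G\to H$ with coefficients in $U(1)$. We have
\[
E_2^{2,1}=\rmH^2(H;B),\qquad E_2^{0,2}=(\Lambda^2B)^H.
\]
The class $[\xi]$ restricts to the identity in $\rmH^1(B^*;B^*)$. By multiplicativity, $[\omega_e]$ lies in the second step of the filtration, and its image in $E_\infty^{2,1}$ is represented by $\pm[e]$.

The only differential that can land in this position is $d_2\colon E_2^{0,2}\to E_2^{2,1}$. The automorphism of $G$ given by $-1$ on $B^*$ and the identity on $H$ acts by $+1$ on the source of $d_2$ and by $-1$ on its target. As $p$ is odd, $d_2=0$. Hence $[e]$ remains nonzero in $E_\infty^{2,1}$.
\end{proof}

\subsection{A locally split gerbe}\label{sec:cup}
Let $V=\F_p^{r+1}$. The additive group of $V$ acts linearly on $\End(V)\oplus V$ by
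\[
v\cdot(m,w)=(m,w+mv).
\]
Let $A$ be the submodule of pairs with $\tr m=0$. Fix $m_0\in\End(V)$ of trace $1$, and define a cocycle $x\in Z^1(V;A)$ by $x(v)=(0,m_0v)$.

\begin{lem}\label{lem:x}
The class $[x]$ is nonzero, but it restricts to zero on every proper subgroup of $V$.
\end{lem}

\begin{proof}
The coboundary of $(m,w)\in A$ is $v\mapsto(0,mv)$. This equals $x$ only if $m=m_0$, which is not traceless. If $U\subsetneq V$, choose a rank one idempotent $\pi$ that kills $U$. Then $(m_0-\pi,0)$ lies in $A$, and its coboundary agrees with $x$ on $U$.
\end{proof}

Now let $H=V\times V$. Write $A_i$ and $x_i$ for the pullbacks of $A$ and $x$ along the $i$th projection, and set
\begin{equation}\label{eq:e}
B=A_1\otimes A_2,\qquad e=x_1\cup x_2\in Z^2(H;B).
\end{equation}

\begin{prop}\label{prop:e}
The cocycle~\eqref{eq:e} has an $r$-local splitting, and $[e]\neq0$.
\end{prop}

\begin{proof}
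Under the K\"unneth isomorphism $[e]$ corresponds to $\pm[x]\otimes[x]$, so it is nonzero.

Let $K\le H$ be $r$-generated. Both projections of $K$ are proper subgroups of $V$. By Lemma~\ref{lem:x} there are $c_i\in A_i$ with $dc_i=x_i$ on $K$. Put $f_K=c_1\cup x_2$, so that $df_K=e|_K$. Any other choice of $c_1$ has the form $c_1+z$ with $z$ fixed by $K$. It changes $f_K$ by
\[
z\cup x_2=d(z\cup c_2).
\]
So $f_K$ is independent of the choice up to coboundaries. A choice of $c_1$ for $K$ is also a valid choice for any subgroup of $K$, and compatibility follows.
\end{proof}

\begin{thm}\label{thm:local}
For every $r$ and every odd prime $p$, there are a finite $p$-group $G$ and a cocycle $\omega\in Z^3(G;U(1))$ with $[\omega]\ne0$ that has an $r$-local splitting.
\end{thm}

\begin{proof}
Apply Lemmas~\ref{lem:transfer} and~\ref{lem:nonzero} to the cocycle of Proposition~\ref{prop:e}.
\end{proof}

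\section{Link invariants of twisted doubles}\label{sec:links}

In \S\ref{sec:flat} and in Proposition~\ref{prop:agree}, we fix $r\ge3$ and a cocycle $\omega$ on $G$ with an $r$-local splitting $\{t_K\}$. The equivalences $F_{t_K}$ need not assemble into a functor on $\cZ(G,\omega)$. We show that they do assemble on isomorphism classes of objects, and that this is enough to compare link invariants.

\subsection{Untwisting simple objects}\label{sec:flat}

\begin{lem}\label{lem:flat}
There is a bijection $X\mapsto X^\flat$ between isomorphism classes of simple objects of $\cZ(G,\omega)$ and of $\cZ(G,1)$, such that
\begin{equation}\label{eq:flat}
F_{t_K}(X|_K)\cong X^\flat|_K
\end{equation}
for every $r$-generated subgroup $K\le G$.
\end{lem}

\begin{proof}
For commuting elements $x,g\in G$, define
\[
\epsilon(x,g)=\frac{t_K(x,g)}{t_K(g,x)},
\]
where $K$ is any $r$-generated subgroup containing both. A coboundary is symmetric on commuting pairs. Comparing $K$ with $\langle x,g\rangle$ in Definition~\ref{defn:local} therefore shows that $\epsilon(x,g)$ does not depend on $K$.

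Fix $g$, and let $x,y\in C(g)$. The subgroup $\langle g,x,y\rangle$ is $r$-generated, so we may substitute $\omega=dt_{\langle g,x,y\rangle}$ in~\eqref{eq:twisted}. The multiplier becomes
\[
\frac{\omega(x,y,g)\,\omega(g,x,y)}{\omega(x,g,y)}=\frac{\epsilon(x,g)\,\epsilon(y,g)}{\epsilon(xy,g)}.
\]
Hence replacing $x\triangleright$ by $\epsilon(x,g)\,x\triangleright$ is an equivalence from projective representations of $C(g)$ with this multiplier to linear representations of $C(g)$. Choose one element $g$ in each conjugacy class and apply this equivalence. This defines the bijection $X\mapsto X^\flat$.

We claim that the character of $X^\flat$ is
\[
\chi(g,x)=\epsilon(x,g)\tr(x\triangleright\mid X_g)
\]
for every commuting pair. This is true by definition when $g$ is one of the chosen representatives. So it suffices to show that $\chi(g,x)=\chi(ygy^{-1},yxy^{-1})$ for $y\in G$. Take $K=\langle g,x,y\rangle$. By~\eqref{eq:untwist}, the restriction of $\chi$ to commuting pairs in $K$ is the character of $F_{t_K}(X|_K)$. That character is invariant under conjugation by $y$, which proves the claim.

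For any $r$-generated $K$, both sides of~\eqref{eq:flat} now have as character the restriction of $\chi$. They are isomorphic by Example~\ref{ex:untwisted}.
\end{proof}

\subsection{Comparing the invariants}

\begin{prop}\label{prop:agree}
Under the bijection $X\mapsto X^\flat$, the categories $\cZ(G,\omega)$ and $\cZ(G,1)$ agree up to rank $r$.
\end{prop}

\begin{proof}
Let $L$ be a colored framed oriented link whose group is $r$-generated. Write it as the closure of a braid $\beta$ with strands colored $X^1,\dots,X^m$. The tensor product of the colors is the direct sum of the spaces
\[
X_{\mathbf g}=X^1_{g_1}\otimes\dots\otimes X^m_{g_m},\qquad\mathbf g=(g_1,\dots,g_m)\in G^m.
\]
A crossing changes a pair of adjacent degrees by $(g,h)\mapsto(ghg^{-1},g)$ or its inverse. So $\beta$ permutes the summands according to Artin's action on $G^m$, and the invariant of $L$ is
\begin{equation}\label{eq:sum}
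\sum_{\beta\mathbf g=\mathbf g}\tr(\beta\mid X_{\mathbf g}).
\end{equation}
The same formula holds in $\cZ(G,1)$ for the colors $(X^i)^\flat$. We compare the two sums term by term.

By Artin's presentation of the link group, a fixed tuple $\mathbf g$ defines a homomorphism $\pi_1(S^3\setminus L)\to G$ with image $K=\langle g_1,\dots,g_m\rangle$. Thus $K$ is $r$-generated. As $\beta$ acts on $X_{\mathbf g}$, all the degrees that occur lie in $K$, and only the restrictions of $\omega$ and $\triangleright$ to $K$ are used. The term of~\eqref{eq:sum} indexed by $\mathbf g$ can therefore be computed in $\cZ(K,\omega|_K)$, with colors $X^i|_K$. Likewise the corresponding term for $\cZ(G,1)$ can be computed in $\cZ(K,1)$, with colors $(X^i)^\flat|_K$.

The tensor structure of the braided functor $F_{t_K}$ and the isomorphisms~\eqref{eq:flat} give a linear isomorphism
\[
X^1|_K\otimes\dots\otimes X^m|_K\;\cong\;(X^1)^\flat|_K\otimes\dots\otimes(X^m)^\flat|_K
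\]
that commutes with $\beta$. Here we use the same isomorphism~\eqref{eq:flat} for all strands of a given component. The tensor structure is a scalar on each summand, and the isomorphisms~\eqref{eq:flat} are graded. So the summands indexed by $\mathbf g$ correspond, and the two terms are equal.
\end{proof}

\begin{thm}\label{thm:links}
Let $r\ge3$ and let $(G,\omega)$ be as in Theorem~\ref{thm:local}. Then:
\begin{enumerate}
\item $\cZ(G,\omega)$ and $\cZ(G,1)$ agree up to rank $r$;
\item they assign the same invariant to every closed connected oriented 3-manifold with $r$-generated fundamental group;
\item their mapping class group representations for the closed surface of genus $\gamma$ are isomorphic whenever $2\gamma+1\le r$;
\item they are inequivalent as braided fusion categories.
\end{enumerate}
\end{thm}

\begin{proof}
Part (1) is Proposition~\ref{prop:agree}. In (2), each $\rho$ in~\eqref{eq:DW} has $r$-generated image, so $\rho^*[\omega]=0$. In (3), the fundamental group of every mapping torus is $(2\gamma+1)$-generated. By (2) the two representations have the same character. Being unitary, they are isomorphic.

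For (4), the class $[\omega]$ is a nontrivial character of $\rmH_3(G;\mathbb Z)$. Every element of this group has the form $\rho_*[Y]$ for a closed connected oriented 3-manifold $Y$. So for some $Y$, one of the terms in~\eqref{eq:DW} differs from $1$. All terms have absolute value $1$, and therefore
\[
{\rm Re}\,Z_\omega(Y)<\frac{|\Hom(\pi_1(Y),G)|}{|G|}=Z_1(Y).
\]
A braided equivalence would preserve the spherical structures, and hence the invariant of $Y$.
\end{proof}

\begin{cor}\label{cor:finite}
Fix finitely many framed oriented links, possibly empty, in closed oriented 3-manifolds, and finitely many closed surfaces. There are two inequivalent unitary modular categories with a bijection of simple objects under which all colorings of these links have equal invariants. Moreover, their mapping class group representations for these surfaces are isomorphic.
\end{cor}

\begin{proof}
Choose a surgery presentation for each 3-manifold. The invariant of a colored link in it is then a linear combination of invariants of colorings of a fixed link in $S^3$. The coefficients depend only on dimensions and twists, which are determined by the invariants of framed unknots. Only finitely many links in $S^3$ are involved, so Theorem~\ref{thm:links} applies for $r$ large enough.
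\end{proof}

\begin{rmk}
The category $\cZ(G,1)$ is defined over $\mathbb Q$, so it is equivalent to each of its Galois conjugates. Unlike the examples of~\cite{MS}, the two categories in Theorem~\ref{thm:links} are therefore not Galois conjugate.
\end{rmk}

\section{The Weisfeiler--Leman dimension of finite groups}\label{sec:WL}

We now compare a group extension with its split counterpart. After recalling the relevant game in \S\ref{sec:game}, we show in \S\ref{sec:strategy} that local trivializations of a gerbe give a winning strategy. In \S\ref{sec:expander} we construct gerbes of optimal size.

\subsection{Background: The bijective pebble game}\label{sec:game}
Two players, Spoiler and Duplicator, play on finite groups $E_0$ and $E$ of the same order. There are $r$ pairs of pebbles, initially off the board. Each round has three steps:
\begin{enumerate}
\item Spoiler picks up one pair of pebbles;
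\item Duplicator chooses a bijection $\Phi\colon E_0\to E$;
\item Spoiler chooses $g\in E_0$ and places the pair on $g$ and $\Phi(g)$.
\end{enumerate}
Spoiler wins if at some point the correspondence between pebbled elements fails to extend to an isomorphism of the subgroups they generate. Duplicator wins if she can prevent this forever.

If Duplicator wins with $k+1$ pairs of pebbles, then the $k$-dimensional Weisfeiler--Leman algorithm does not distinguish $E_0$ from $E$~\cite{Hella,BS1}. This applies to Versions~I and~II of the algorithm in~\cite{BS1}. Using their Version~III changes the dimension by at most a constant factor. The \emph{Weisfeiler--Leman dimension} of a group is the least $k$ for which the algorithm distinguishes it from all nonisomorphic groups. A group of order $N$ has a generating set with at most $\log_2N$ elements, so its dimension is $O(\log N)$.

\subsection{From local trivializations to winning strategies}\label{sec:strategy}
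Consider an extension of finite groups
\begin{equation}\label{eq:groupext}
1\to B\to E\to H\to1
\end{equation}
with $B$ abelian, and let $E_0=B\rtimes H$ be the split extension with the same action. A \emph{lift} over $K\le H$ is a homomorphism $s\colon K\to E$ covering the inclusion of $K$. Suppose $E$ is the set $B\times H$ with multiplication twisted by a cocycle $e$. Then the lifts are the maps $k\mapsto(-f(k),k)$ with $df=e|_K$. This is the analogue of Proposition~\ref{prop:source} for gerbes.

\begin{defn}\label{defn:system}
An \emph{$r$-system of lifts} assigns to each subset $\Sigma\subset H$ with $|\Sigma|\le r$ a subgroup $K_\Sigma\supset\Sigma$ and a nonempty set $\mathcal L_\Sigma$ of lifts over $K_\Sigma$. For $\Sigma\subset\Sigma'$ we require that $K_\Sigma\le K_{\Sigma'}$, and that restriction map $\mathcal L_{\Sigma'}$ onto $\mathcal L_\Sigma$.
\end{defn}

\begin{prop}\label{prop:game}
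If~\eqref{eq:groupext} has an $r$-system of lifts, then Duplicator wins the game on $E_0$ and $E$ with $r$ pairs of pebbles.
\end{prop}

\begin{proof}
A lift $s$ over $K$ gives an injective homomorphism
\[
\phi_s\colon B\rtimes K\to E,\qquad(b,k)\mapsto b\,s(k).
\]
Given a position, let $\Sigma$ be the image in $H$ of the pebbled elements of $E_0$. Call the position \emph{good} if there is $s\in\mathcal L_\Sigma$ such that $\phi_s$ sends each pebbled element to its partner. Spoiler has not won in a good position. The initial position is good, and removing a pair of pebbles preserves goodness, by restriction.

Suppose Spoiler has just picked up a pair, so that $|\Sigma|<r$, and let $s\in\mathcal L_\Sigma$ witness goodness. For each $h\in H$, choose $s_h\in\mathcal L_{\Sigma\cup\{h\}}$ extending $s$. Duplicator plays
\[
\Phi(b,h)=b\,s_h(h).
\]
This is a bijection, because it is a bijection between the fibers over each $h$. If Spoiler now pebbles $(b,h)$, then $s_h$ shows that the new position is good.
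\end{proof}

\begin{lem}\label{lem:noniso}
If~\eqref{eq:groupext} does not split, then $E$ and $E_0$ are not isomorphic as abstract groups.
\end{lem}

\begin{proof}
We count homomorphisms from $H$. Given $\rho\colon H\to H$, let $B_\rho$ denote $B$ with the action pulled back along $\rho$. The homomorphisms $H\to E$ covering $\rho$ form either the empty set or a torsor over $Z^1(H;B_\rho)$. The same holds for $E_0$, where the set is never empty. For $E$ it is empty when $\rho$ is the identity. Summing over $\rho$ gives $|\Hom(H,E)|<|\Hom(H,E_0)|$.
\end{proof}

\begin{ex}\label{ex:unbounded}
An $r$-local splitting $\{f_K\}$ of $e$ gives an $r$-system of lifts. Take $K_\Sigma=\langle\Sigma\rangle$, and let $\mathcal L_\Sigma$ consist of the lifts defined by $f_{K_\Sigma}+db$ for $b\in B$. Restriction is surjective because each coboundary $db$ is defined on all of $H$. By Proposition~\ref{prop:e}, Proposition~\ref{prop:game} and Lemma~\ref{lem:noniso}, the Weisfeiler--Leman dimension of finite groups is unbounded. The groups obtained in this way have order $p^{O(r^4)}$.
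\end{ex}

\subsection{Gerbes from dimension expanders}\label{sec:expander}
Definition~\ref{defn:system} does not ask for a preferred class of lifts. We use this freedom to reduce the order to $p^{O(r)}$. Here $p$ is any prime.

In this subsection a \emph{module} is a representation over $\F_p$ of the quiver with two vertices and nine parallel arrows. That is, it is a graded vector space $X=X_1\oplus X_2$ with linear maps $T_1,\dots,T_9\colon X_1\to X_2$, which we extend by zero on $X_2$. Submodules and homomorphisms respect the grading. Put
\[
\delta(X)=\dim X_2-\dim X_1.
\]
This function is additive in short exact sequences. In particular, submodules $P$ and $Q$ of a module satisfy
\begin{equation}\label{eq:modular}
\delta(P+Q)+\delta(P\cap Q)=\delta(P)+\delta(Q).
\end{equation}
Fix $r\geq1$ and let $n=80r$.

\begin{lem}\label{lem:expander}
There is a module $M$ with $M_1=M_2=\F_p^n$ and $T_1={\rm id}$, such that $\dim\sum_iT_iU\ge2\dim U$ for every subspace $U\subset M_1$ with $\dim U\le n/4$.
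\end{lem}

Fix such an $M$. The map $T_1$ is surjective in every quotient of $M$, so
\begin{equation}\label{eq:quot}
\delta(Q)\le0\qquad\text{for every quotient $Q$ of $M$.}
\end{equation}

\begin{lem}\label{lem:AR}
There is a module $B$ of dimension $79n$ such that $\Ext^1(X,B)\cong\Hom(M,X)^*$ for all modules $X$.
\end{lem}

These two lemmas are proved in Appendices~\ref{app:expander} and~\ref{app:AR}. Taking $X=M$ in Lemma~\ref{lem:AR}, we obtain a nonsplit extension of modules
\begin{equation}\label{eq:W}
0\to B\to W\to M\to0.
\end{equation}

We next single out submodules of $M$ over which splittings of~\eqref{eq:W} can always be extended. Call a submodule $P\subset M$ \emph{small} if $\dim P_1\le20r$. By Lemma~\ref{lem:expander},
\begin{equation}\label{eq:small}
\dim P_1\le\delta(P)\qquad\text{for every small $P$.}
\end{equation}
For a set $S\subset M$ with $|S|\le r$, a \emph{minimizer} for $S$ is a small submodule containing $S$ whose value of $\delta$ is least among all such submodules.

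\begin{lem}\label{lem:closure}
Every $S\subset M$ with $|S|\le r$ has a largest minimizer $\cl(S)$. We have $\cl(\varnothing)=0$, and $\cl(S)\subset\cl(S')$ whenever $S\subset S'$ and $|S'|\le r$.
\end{lem}

\begin{proof}
The smallest submodule containing $S$ has dimension at most $r$ in degree $1$ and at most $10r$ in degree $2$. It is small and has $\delta\le10r$. So minimizers exist, and by~\eqref{eq:small} each has dimension at most $10r$ in degree $1$. The sum of two minimizers, for the same set or for different sets, is therefore small.

Let $S\subset S'$, and let $P$ and $P'$ be minimizers for $S$ and $S'$. The submodule $P\cap P'$ is small and contains $S$, so $\delta(P\cap P')\ge\delta(P)$. By~\eqref{eq:modular}, $\delta(P+P')\le\delta(P')$. Hence $P+P'$ is a minimizer for $S'$. The case $S=S'$ shows that there is a largest minimizer, and the general case gives monotonicity. Finally, \eqref{eq:small} shows that the only small submodule with $\delta\le0$ is zero.
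\end{proof}

\begin{lem}\label{lem:extend}
Let $S\subset S'\subset M$ with $|S'|\le r$. Every module splitting of~\eqref{eq:W} over $\cl(S)$ extends to a module splitting over $\cl(S')$.
\end{lem}

\begin{proof}
Write $P=\cl(S)$ and $P'=\cl(S')$. The image of a homomorphism $M\to P'/P$ has the form $P''/P$ with $P\subset P''\subset P'$. Then $P''$ is small, and $\delta(P'')\le\delta(P)$ by~\eqref{eq:quot}. So $P''$ is a minimizer for $S$, which forces $P''=P$. Thus $\Hom(M,P'/P)=0$, and Lemma~\ref{lem:AR} gives $\Ext^1(P'/P,B)=0$.

Let $s\colon P\to W$ be a splitting, and let $W'\subset W$ be the preimage of $P'$. Then $W'/s(P)$ is an extension of $P'/P$ by $B$, so it contains a submodule complementary to $B$. The preimage of this submodule in $W'$ contains $s(P)$ and maps isomorphically onto $P'$. The inverse of that isomorphism extends $s$.
\end{proof}

It remains to pass from modules to groups. For a module $X$, let
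\[
\Gamma(X)=X\rtimes\F_p^9,
\]
where $(a_1,\dots,a_9)$ acts on $X$ by $1+\sum_ia_iT_i$. This is an action because $T_iT_j=0$. The commutator subgroup of $\Gamma(X)$ lies in the central subgroup $X_2$, so $\Gamma(X)$ has class at most $2$. It is generated by elements of order $p$, so it has exponent $p$ if $p$ is odd.

\begin{thm}\label{thm:WL}
The groups $\Gamma(B\oplus M)$ and $\Gamma(W)$ have order $p^{6480r+9}$ and are not isomorphic. Duplicator wins the game on them with $r$ pairs of pebbles. Consequently, the largest Weisfeiler--Leman dimension of a group of order at most $N$ is $\Theta(\log N)$.
\end{thm}

\begin{proof}
Both modules have dimension $81n=6480r$. The sequence~\eqref{eq:W} gives a group extension
\[
1\to B\to\Gamma(W)\to\Gamma(M)\to1,
\]
whose split counterpart is $\Gamma(B\oplus M)$.

Suppose this group extension splits. The splitting restricts to a linear section $s\colon M\to W$. Since $W$ is abelian, $s$ is $\F_p^9$-equivariant, and so it commutes with each $T_i$. The $T_i$ are homogeneous of degree one, so the degree-preserving component of $s$ also commutes with them. That component is still a section. It splits~\eqref{eq:W}, which is a contradiction. By Lemma~\ref{lem:noniso} the two groups are not isomorphic.

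For $\Sigma\subset\Gamma(M)$ with $|\Sigma|\le r$, let $S\subset M$ be the set of $M$-coordinates of its elements. Put $K_\Sigma=\Gamma(\cl(S))$. Let $\mathcal L_\Sigma$ consist of the maps $(m,a)\mapsto(s(m),a)$, where $s$ is a module splitting over $\cl(S)$. By Lemma~\ref{lem:closure} the subgroups $K_\Sigma$ increase with $\Sigma$, and $\mathcal L_\varnothing$ is nonempty. By Lemma~\ref{lem:extend} the restriction maps are surjective, and in particular every $\mathcal L_\Sigma$ is nonempty. So we have an $r$-system of lifts, and Proposition~\ref{prop:game} applies.

For $r\geq 3$, both groups therefore have Weisfeiler--Leman dimension at least $r$. Taking $p=2$ gives the lower bound $\Omega(\log N)$. The upper bound was recalled in \S\ref{sec:game}.
\end{proof}

\appendix

\section{Proof of Lemma~\ref{lem:expander}}\label{app:expander}

This is the usual probabilistic construction of dimension expanders. Choose the matrices $T_2,\dots,T_9$ independently and uniformly at random. If the conclusion fails, then for some $1\le u\le n/4$ there are subspaces $U$ of dimension $u$ and $U'$ of dimension $2u$ with $T_iU\subset U'$ for $2\le i\le9$. There are at most $p^{3un}$ such pairs of subspaces. For each pair, the eight inclusions hold with probability
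\[
p^{-8u(n-2u)}\le p^{-4un}.
\]
So the probability of failure is at most $\sum_{u\ge1}p^{-un}=1/(p^n-1)$, which is less than~$1$.\qed

\section{Proof of Lemma~\ref{lem:AR}}\label{app:AR}

The module $B$ is the Auslander--Reiten translate of $M$, and the lemma is a case of the Auslander--Reiten formula \cite[Chapter~IV]{ASS}. We include the argument in order to compute the dimension.

Let $\Lambda$ be the path algebra of the quiver. It is hereditary. Its indecomposable projective modules $P(1)$ and $P(2)$ have dimension vectors $(1,9)$ and $(0,1)$. The Nakayama functor $\nu=\Hom(-,\Lambda)^*$ is right exact. It sends $P(1)$ and $P(2)$ to the indecomposable injective modules, with dimension vectors $(1,0)$ and $(9,1)$ respectively. For projective $P$ there is a natural isomorphism $\Hom(X,\nu P)\cong\Hom(P,X)^*$.

The module $M$ is generated by $M_1$, so it has a projective resolution
\[
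0\to P(2)^{8n}\to P(1)^n\to M\to0.
\]
A nonzero submodule of $\Lambda$ is projective, and so has $\delta>0$. By~\eqref{eq:quot} we get $\Hom(M,\Lambda)=0$, that is, $\nu M=0$. Define $B$ by the resulting exact sequence
\[
0\to B\to\nu P(2)^{8n}\to\nu P(1)^n\to0.
\]
Then $\dim B=80n-n=79n$. The sequence is an injective resolution of $B$, so
\[
\Ext^1(X,B)\cong{\rm coker}\big(\Hom(P(2)^{8n},X)^*\to\Hom(P(1)^n,X)^*\big)\cong\Hom(M,X)^*.
\]
This proves the lemma.\qed

\begin{thebibliography}{99}

\bibitem{ASS}
I.~Assem, D.~Simson, and A.~Skowro\'nski, \emph{Elements of the representation theory of associative algebras, Vol.~1}, Cambridge University Press, 2006.

\bibitem{ABD}
A.~Atserias, A.~Bulatov, and A.~Dawar, \emph{Affine systems of equations and counting infinitary logic}, Theoret. Comput. Sci. \textbf{410} (2009).

\bibitem{BCMNP}
D.~Berwick-Evans, E.~Cliff, L.~Murray, A.~Nakade, and E.~Phillips, \emph{Flat principal 2-group bundles and flat string structures}, arXiv preprint (2021).

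\bibitem{BDGRTW}
P.~Bonderson, C.~Delaney, C.~Galindo, E.~Rowell, A.~Tran, and Z.~Wang, \emph{On invariants of modular categories beyond modular data}, J. Pure Appl. Algebra \textbf{223} (2019).

\bibitem{BS1}
J.~Brachter and P.~Schweitzer, \emph{On the Weisfeiler--Leman dimension of finite groups}, Proceedings of LICS (2020).

\bibitem{BS2}
\bysame, \emph{A systematic study of isomorphism invariants of finite groups via the Weisfeiler--Leman dimension}, Proceedings of ESA (2022).

\bibitem{CFI}
J.-Y.~Cai, M.~F\"urer, and N.~Immerman, \emph{An optimal lower bound on the number of variables for graph identification}, Combinatorica \textbf{12} (1992).

\bibitem{DKP}
C.~Delaney, S.~Kim, and J.~Plavnik, \emph{Zesting produces modular isotopes and explains their topological invariants}, arXiv preprint (2021).

\bibitem{DT}
C.~Delaney and A.~Tran, \emph{A systematic search of knot and link invariants beyond modular data}, arXiv preprint (2018).

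\bibitem{DPR}
R.~Dijkgraaf, V.~Pasquier, and P.~Roche, \emph{Quasi Hopf algebras, group cohomology and orbifold models}, Nuclear Phys. B Proc. Suppl. \textbf{18B} (1990).

\bibitem{DW}
R.~Dijkgraaf and E.~Witten, \emph{Topological gauge theories and group cohomology}, Comm. Math. Phys. \textbf{129} (1990).

\bibitem{EGNO}
P.~Etingof, S.~Gelaki, D.~Nikshych, and V.~Ostrik, \emph{Tensor categories}, Math. Surveys Monogr. 205, Amer. Math. Soc., 2015.

\bibitem{ENO}
P.~Etingof, D.~Nikshych, and V.~Ostrik, \emph{On fusion categories}, Ann. of Math. \textbf{162} (2005).

\bibitem{GL}
J.~Grochow and M.~Levet, \emph{On the parallel complexity of group isomorphism via Weisfeiler--Leman}, Proceedings of FCT (2023).

\bibitem{Hella}
L.~Hella, \emph{Logical hierarchies in PTIME}, Inform. and Comput. \textbf{129} (1996).

\bibitem{Hrushovski}
E.~Hrushovski, \emph{A new strongly minimal set}, Ann. Pure Appl. Logic \textbf{62} (1993).

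\bibitem{KMS}
A.~Kulkarni, M.~Mignard, and P.~Schauenburg, \emph{A topological invariant for modular fusion categories}, arXiv preprint (2018).

\bibitem{LZ}
A.~Lubotzky and E.~Zelmanov, \emph{Dimension expanders}, J. Algebra \textbf{319} (2008).

\bibitem{MS}
M.~Mignard and P.~Schauenburg, \emph{Modular categories are not determined by their modular data}, Lett. Math. Phys. \textbf{111} (2021).

\bibitem{Naidu}
D.~Naidu, \emph{Categorical Morita equivalence for group-theoretical categories}, Comm. Algebra \textbf{35} (2007).

\bibitem{Quillen}
D.~Quillen, \emph{The spectrum of an equivariant cohomology ring.~I}, Ann. of Math. \textbf{94} (1971).

\bibitem{Reineke}
M.~Reineke, \emph{Dimension expanders via quiver representations}, arXiv preprint (2022).

\bibitem{TV}
V.~Turaev and A.~Virelizier, \emph{Monoidal categories and topological field theory}, Progress in Mathematics 322, Birkh\"auser, 2017.

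\bibitem{WW}
X.~Wen and X.-G.~Wen, \emph{Distinguish modular categories and 2+1D topological orders beyond modular data: mapping class group of higher genus manifold}, arXiv preprint (2019).

\bibitem{Willerton}
S.~Willerton, \emph{The twisted Drinfeld double of a finite group via gerbes and finite groupoids}, Algebr. Geom. Topol. \textbf{8} (2008).

\bibitem{Wilson}
J.~B.~Wilson, \emph{The threshold for subgroup profiles to agree is logarithmic}, Theory Comput. \textbf{15} (2019).

\end{thebibliography}

\end{document}
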